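\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The simplex Hilbert transform along curves]{The Boundedness of the Simplex Hilbert Transform and Maximal Function along monomial curves in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Simplex Hilbert transform along curves, twisted paraproduct, variation norm, heat flow, shifted square function.}

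\begin{document}

\begin{abstract}
Let $n\ge2$ and let $\G(t)=(t^{d_1},\dots,t^{d_n})$, where the $d_i$ are distinct positive integers. We prove that the simplex Hilbert transform along $\G$,
$$H_\G(f_1,\dots,f_n)(x):=\mathrm{p.v.}\int_\R\prod_{i=1}^n f_i(x+t^{d_i}e_i)\,\frac{dt}{t},\qquad x\in\R^n,$$
maps $L^{p_1}\times\dots\times L^{p_n}$ into $L^r$ whenever $1<p_i<\infty$ and $\frac1r=\sum_i\frac1{p_i}\le1$. The same holds for the associated maximal function and for the $\varrho$-variation of the truncations, $\varrho>2$. The main step is a bound for the $n$-linear twisted paraproduct in the whole range $1<p_i<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about two $n$-linear operators in which each input is sampled along its own coordinate axis. Fix $n\ge 2$ and a curve $\G(t)=(t^{d_1},\dots,t^{d_n})$ with distinct positive integer exponents. For $\vec f=(f_1,\dots,f_n)$, $x\in\R^n$ and $0<a\le b$ put
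\begin{align}
H_{a,b}(\vec f)(x)&:=\int_{a<|t|<b}\prod_{i=1}^n f_i(x+t^{d_i}e_i)\,\frac{dt}{t},\label{defH}\\
M_\G(\vec f)(x)&:=\sup_{b>0}\frac1{2b}\int_{-b}^b\prod_{i=1}^n|f_i(x+t^{d_i}e_i)|\,dt.\label{defM}
\end{align}
The \emph{simplex Hilbert transform} $H_\G$ is the limit of $H_{a,b}$ as $a\to0$ and $b\to\infty$. It is a universal object in the curved theory. Estimates for it pass to the multilinear Hilbert transforms along $\G$ on the line, to their maximally modulated versions, and to arbitrary commuting flows.

\subsection{Historical background and motivation}

The earlier work closest to ours falls into three groups.

\begin{itemize}
\item \emph{The flat case} $d_1=\dots=d_n=1$. For $n=2$ this is the triangular Hilbert transform, which controls the bilinear Hilbert transform of Lacey and Thiele \cite{LT}. Its $L^3\times L^3\to L^{3/2}$ bound, together with a variational version, was recently obtained in \cite{OAI}. For $n\ge3$ there are cancellation estimates \cite{DKT}, but we know of no $L^p$ bound.

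\item \emph{The non-flat case on the line.} The bilinear Hilbert transform along curves was treated by Li \cite{Li} for monomials and by Lie \cite{Lie1,Lie2} for a general class of non-flat curves. Gaitan and Lie \cite{GL} proved bounds with $r\ge1$ for the corresponding maximal function. They also pointed out that the maximal and the singular operator need different arguments only in their low frequency parts. The trilinear Hilbert transform along the moment curve is due to Hu and Lie \cite{HL}, the multilinear maximal function was studied by Becker and Krause \cite{BK}, and the multilinear Hilbert transform along moment curves was bounded by Guo, Li and Zhan \cite{GLZ}.

\item \emph{The non-flat simplex case.} Christ, Durcik and Roos \cite{CDR} bounded $H_\G$ for $\G=(t,t^2)$ and $1\le r<2$. Very recently Durcik, Fraccaroli and Roos \cite{DFR} treated a three-dimensional version. To our knowledge no $L^p$ bound for $H_\G$ was available when $n\ge4$.
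\end{itemize}

The single scale smoothing inequality for \eqref{defH} is known in all dimensions, by work of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. The remaining obstacle is the low frequency part. On the line this is a paraproduct of classical type. In the simplex setting it is a \emph{twisted paraproduct}, in which every function is smoothed in a different variable. The bilinear twisted paraproduct arose in work of Demeter and Thiele \cite{DT}, and Kova\v{c} \cite{Kov} bounded it for $r<2$, using also a decomposition of Bernicot \cite{Ber}. In dimension $n$, repeated use of Cauchy--Schwarz leads to forms with $2^n$ inputs, and the known local bounds for these require exponents larger than $2^{n-1}$, see \cite{DST}. For $n\ge3$, no $n+1$ such exponents satisfy the H\"older relation.

\subsection{The main results}

For a quantity $F_{a,b}$ indexed by intervals, write
$$V^\varrho F:=\sup_{N}\ \sup_{0<t_0\le\dots\le t_N}\Big(\sum_{\nu=1}^N|F_{t_{\nu-1},t_\nu}|^\varrho\Big)^{1/\varrho}.$$
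This dominates $\sup_{a,b}|F_{a,b}|$. Throughout the paper,
\begin{equation}\label{exp}
1<p_1,\dots,p_n<\infty,\qquad\frac1r=\frac1{p_1}+\dots+\frac1{p_n}.
\end{equation}

\begin{theorem}\label{main}
Let $n\ge2$, let $d_1,\dots,d_n$ be distinct positive integers and let $\varrho>2$. For all exponents \eqref{exp} with $r\ge1$,
\begin{equation}\label{mainest}
\|V^\varrho H(\vec f)\|_r+\|M_\G(\vec f)\|_r\lesssim\prod_{i=1}^n\|f_i\|_{p_i}.
\end{equation}
In particular, the principal value $H_\G(\vec f)$ exists almost everywhere, and $H_\G$ maps $L^{p_1}\times\dots\times L^{p_n}$ boundedly into $L^r$. Moreover, \eqref{mainest} holds on an open set of tuples \eqref{exp} containing all those with $r\ge1$.
\end{theorem}

\begin{observation}
One cannot in general allow $p_j=\infty$. Suppose that $d_j$ is odd, $p_j=\infty$, and the other exponents are finite. Let $x'$ denote the variables other than $x_j$. Take $f_j=\one_{[2\eta,1]}(x_j)$ and $f_i=\one_{[-2,2]^{n-1}}(x')\one_{[0,\eta]}(x_j)$ for $i\ne j$. For small $\eta$ we have $H_\G(\vec f)\gtrsim\log\frac1\eta$ on a set of measure at least $\eta$, while $\prod\|f_i\|_{p_i}\approx\eta^{1/r}$.
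\end{observation}

The principal ingredient is a theorem on twisted paraproducts, for which curvature is irrelevant. Define the partial heat extensions and the paraproduct by
\begin{equation}\label{defPi}
u_i(t):=\exp(2t^{2d_i}\p_i^2)f_i,\qquad\Pi_{a,b}(\vec f):=\int_a^b u_1(t)\cdots u_{n-1}(t)\,\dot u_n(t)\,dt.
\end{equation}

\begin{theorem}\label{para}
Let $n\ge2$, let $d_1,\dots,d_n$ be positive reals, not necessarily distinct, and let $\varrho>2$. For all exponents \eqref{exp},
$$\|V^\varrho\Pi(\vec f)\|_r\lesssim\prod_{i=1}^n\|f_i\|_{p_i}.$$
\end{theorem}

Already for $n=2$, these theorems remove the restriction $r<2$ from \cite{CDR} and \cite{Kov}. We also record two consequences.

\begin{corollary}\label{cor}
Let $d_1,\dots,d_n$ be as in Theorem \ref{main}, and assume \eqref{exp}.

\noindent i) Let $T_1^s,\dots,T_n^s$ be commuting, measurable, measure preserving flows on a $\sigma$-finite space $\Omega$, and let $r\ge1$, $\varrho>2$. Then the $\varrho$-variation of
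$$\int_{a<|t|<b}\prod_{i=1}^nf_i\big(T_i^{t^{d_i}}\omega\big)\,\frac{dt}t$$
has $L^r(\Omega)$ norm $\lesssim\prod\|f_i\|_{p_i}$. Hence these integrals converge almost everywhere as $a\to0$ and $b\to\infty$.

\noindent ii) Let $m_1,\dots,m_k$ be distinct positive integers outside $\{d_1,\dots,d_n\}$, and let $r>1$. Then
$$\sup_{\lambda\in\R^k}\ \sup_{a<b}\Big|\int_{a<|t|<b}f_1(x+t^{d_1})\cdots f_n(x+t^{d_n})\,e^{\mathrm{i}(\lambda_1t^{m_1}+\dots+\lambda_kt^{m_k})}\,\frac{dt}t\Big|$$
has $L^r(\R)$ norm $\lesssim\prod\|f_i\|_{L^{p_i}(\R)}$.
\end{corollary}

When all the flows are the translation flow on $\R$, part i) gives a variational form of the Banach range bounds of \cite{HL,GLZ}. We do not determine the optimal range below $r=1$, and we do not treat curves other than monomial ones.

\subsection{Main ideas; relevance}

Following \cite{GL}, we use one decomposition for both operators. Write $f_i(x+t^{d_i}e_i)=u_i(|t|)+v_i(t)$ and expand the product. Terms containing at least two factors $v_i$ are estimated by the scheme of \cite{Lie2,GL,CDR}: single scale smoothing is interpolated with bounds for shifted square functions. Terms containing exactly one factor $v_i$ are harmless for $M_\G$, and for $H_\G$ they lead to $\Pi$. The proof of Theorem \ref{para} has three steps.

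\begin{itemize}
\item \emph{From $n$ directions to two.} For fixed $x$, regard $\Pi$ as an integral along the path $(u_1,\dots,u_n)$, which has finite $3$-variation. We replace $u_1\cdots u_{n-1}$ by its first order Taylor polynomials at stopping times. Each resulting term involves only two of the functions $u_i$. This is the principle behind Lyons' rough integration \cite{Ly}. It was connected with paraproducts in \cite{DMT,KZ}, and the twisted paraproduct was viewed as a non-adapted stochastic integral in \cite{KS}.

\item \emph{A convex sequence of energies.} To test a two-dimensional term on a set $E$, we normalize the heat flows by the density of $E$, cut off from below at height $\delta$. Integration by parts then produces an infinite sequence of energies rather than a closed inequality. However, their logarithms are approximately convex in the index.

\item \emph{A crude bound, almost uniform in the index.} The square root of the $m$-th energy increases by at most $O(1/\delta)$ when $m$ increases by two. The proof is a weighted version of the telescoping argument of Kova\v{c} \cite{Kov}, in the Gaussian form due to Durcik \cite{Dur}. A convex sequence that grows so slowly is almost flat at its beginning. This improves the loss from $\delta^{-1}$ to $\delta^{-\e}$, and interpolation removes what is left.
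\end{itemize}

Theorem \ref{para} depends only on classical one-variable estimates and interpolation. Theorem \ref{main} uses in addition the smoothing inequality of \cite{KMPWW}.

\section{Notation}

Implicit constants may depend on $n$, $\varrho$, the $d_i$ and the Lebesgue exponents. A dot denotes $\p_t$, and the variable $x$ is often suppressed. We write $M_i$ for the Hardy--Littlewood maximal operator in the variable $x_i$. We write $\Delta^i_l$ for smooth Littlewood--Paley projections to $2^{l-1}\le|\xi_i|\le2^{l+1}$, with $\sum_l\Delta_l^i=\mathrm{Id}$. Let $\phi_s(y)=(4\pi s)^{-1/2}e^{-y^2/4s}$ be the heat kernel, and set
$$s_i(t):=t^{2d_i},\qquad P^i_t:=e^{s_i(t)\p_i^2},\qquad G_if:=\Big(2\int_0^\infty e^{s\p_i^2}\big|\p_ie^{s\p_i^2}f\big|^2\,ds\Big)^{1/2}.$$
Thus $u_i(t)=P_t^iP_t^if_i$, and $\|G_if\|_2=\|f\|_2$ by Plancherel. For a function $u(t)$, let $\widetilde V^\varrho u$ be $\sup_t|u(t)|$ plus the $\varrho$-variation of its increments. This quantity is submultiplicative.

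We use the following classical facts, for $1<p<\infty$ and $\varrho>2$. The first three are applied on lines parallel to a coordinate axis.

\begin{itemize}
\item[(F1)] If $u$ is the heat extension of $f$, or the family of truncated Hilbert transforms of $f$, then $\|\widetilde V^\varrho u\|_p\lesssim\|f\|_p$. See \cite{JSW,CJRW}.

\item[(F2)] Let $\kappa$ have bounded variation and integral zero, with $|\kappa(y)|\lesssim(1+|y|)^{-2}$, and put $\kappa_\tau=\tau^{-1}\kappa(\cdot/\tau)$. Then $f\mapsto(\int_0^\infty|\kappa_\tau*f|^2\frac{d\tau}\tau)^{1/2}$ is bounded on $L^p$. So is $G_i$, which is a $g^*$-function with Gaussian weight. See \cite{BCP,St}.

\item[(F3)] For $y\in\R$, the shifted square function $(\sum_l|\Delta_l^if(x+2^{-l}ye_i)|^2)^{1/2}$ has $L^p$ norm $\lesssim\log(2+|y|)\|f\|_p$. See \cite[Lemma 3.3]{GL} and \cite{Lie2}.

\item[(F4)] Convolution with arc length on a compact smooth planar arc of nonvanishing curvature maps $L^{3/2}(\R^2)$ to $L^3(\R^2)$. See \cite{Lit}.
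\end{itemize}

We also use the multilinear Riesz--Thorin and Marcinkiewicz theorems, which allow target exponents below $1$, see \cite[Section 7.2]{Gr}. Suprema and absolute values are linearized before these are applied.

\section{Preliminaries: Decomposition of the operators; Reduction to the main component}

In this section we deduce Theorem \ref{main} from Theorem \ref{para}. Let the $f_i$ be Schwartz functions. For $t\neq0$ and $S\subseteq\{1,\dots,n\}$ define
$$v_i(t):=f_i(x+t^{d_i}e_i)-u_i(|t|),\qquad U_S:=\prod_{i\notin S}u_i,\qquad H^{S,\pm}_{a,b}:=\int_a^bU_S(t)\prod_{i\in S}v_i(\pm t)\,\frac{dt}t.$$
Then
\begin{equation}\label{decH}
H_{a,b}=\sum_S\big(H_{a,b}^{S,+}-H_{a,b}^{S,-}\big),
\end{equation}
and the term $S=\emptyset$ vanishes. If $|S|\le1$, then $|H^{S,\pm}_{a,2a}|\lesssim\prod_iM_if_i$. Hence, for $f_i\ge0$,
\begin{equation}\label{decM}
M_\G(\vec f)\lesssim\prod_{i=1}^nM_if_i+\sum_{|S|\ge2}\sum_\pm V^2H^{S,\pm}.
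\end{equation}

\subsection{Terms with at least two oscillating factors}

\begin{theorem}\label{high}
If $|S|\ge2$, then $\|V^2H^{S,\pm}\|_r\lesssim\prod\|f_i\|_{p_i}$ on an open set of tuples \eqref{exp} containing all those with $r\ge1$.
\end{theorem}

We need the Sobolev smoothing inequality of Kosz, Mirek, Peluse, Wan and Wright, which is the real case of their multilinear Weyl inequality. It concerns averages over $[0,N]$ along polynomials of distinct degrees. For monomials all $N$ are equivalent under dilations, so one may let $N\to\infty$, and it takes the following form.

\begin{theorem}[\cite{KMPWW}]\label{smooth}
Let $k\ge1$, let $d_1,\dots,d_k$ be distinct positive integers, and let $1<q_i<\infty$ with $\frac1q=\sum_{i=1}^k\frac1{q_i}\le1$. There is $c>0$ with the following property. If $R\ge1$, $g_i\in L^{q_i}\cap L^2(\R^k)$, and $\widehat{g_j}$ vanishes on $\{|\xi_j|\le R\}$ for some $j$, then
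$$\Big\|\int_0^\tau\prod_{i=1}^kg_i(x+t^{d_i}e_i)\,dt\Big\|_{q}\lesssim R^{-c}\prod_{i=1}^k\|g_i\|_{q_i},\qquad1\le\tau\le2.$$
\end{theorem}

By Fubini and H\"older, the $g_i$ may depend on further variables.

The reflection $x_i\mapsto(-1)^{d_i}x_i$ lets us consider only the sign $+$. For $m\in\Z$ and $2^k\le t<2^{k+1}$, let $v_{i,m}(t)$ be defined like $v_i(t)$, but with $\Delta^i_{m-kd_i}f_i$ in place of $f_i$. Then $v_i=\sum_mv_{i,m}$, with absolute and locally uniform convergence. For $\mm=(m_i)\in\Z^S$ put $|\mm|=\max|m_i|$, $v_\mm=\prod_{i\in S}v_{i,m_i}$, and
$$A_\mm:=\int_0^\infty|v_\mm(t)|\,\frac{dt}t,\qquad B_\mm:=\sum_{k\in\Z}\sup_{1\le\tau\le2}\Big|\int_{2^k}^{2^k\tau}v_\mm(t)\,\frac{dt}t\Big|\le A_\mm.$$

\begin{lemma}\label{AB}
Let $|S|\ge2$ and $\frac1q=\sum_{i\in S}\frac1{p_i}$, and suppose $\|f_i\|_{p_i}=1$ for $i\in S$. Put $\omega(m)=2^m$ for $m\le0$ and $\omega(m)=1+m$ for $m>0$. Then:
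\begin{enumerate}
\item[i)] $\|A_\mm\|_q\lesssim2^{n|\mm|}$;
\item[ii)] $\|A_\mm\|_q\lesssim\prod_{i\in S}\omega(m_i)$ if $q\ge1$;
\item[iii)] $\|B_\mm\|_q\lesssim2^{-c|\mm|}$ if $q\ge1$, where $c>0$ does not depend on $\mm$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g=\Delta_l^if$, then $|g(x+ye_i)|+2^{-l}|\p_ig(x+ye_i)|\lesssim(1+2^l|y|)M_ig(x)$. We use the bound for $g$ when $m>0$ and the bound for $\p_ig$ when $m\le0$. This gives
\begin{equation}\label{ptw}
|v_{i,m}(t)|\lesssim2^mM_i(\Delta^i_{m-kd_i}f_i),\qquad2^k\le t<2^{k+1}.
\end{equation}
Since $|S|\ge2$,
$$A_\mm\le\int_1^2\prod_{i\in S}\Big(\sum_k|v_{i,m_i}(2^k\tau)|^2\Big)^{1/2}d\tau.$$
Now i) follows from \eqref{ptw} and the inequalities of Fefferman--Stein and Littlewood--Paley. For ii), apply Minkowski's inequality in $\tau$ and then H\"older's inequality. The factors with $m_i\le0$ are estimated by \eqref{ptw}. In a factor with $m_i>0$, the translated part is covered by (F3) with $y=2^{m_i}\tau^{d_i}$, and the heat part by Fefferman--Stein.

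We turn to iii). If $|\mm|=-\min m_i$, it follows from ii). So assume that $|\mm|=m_j=:m>0$. For an integer $L\ge1$, put $\tau_l=1+l/L$. Then $B_\mm\le\sum_{l=1}^LB'_{\tau_l}+B''$, where
$$B'_\tau:=\sum_k\Big|\int_{2^k}^{2^k\tau}v_\mm\,\frac{dt}t\Big|,\qquad B'':=\sum_k\max_{0\le l<L}\int_{2^k\tau_l}^{2^k\tau_{l+1}}|v_\mm|\,\frac{dt}t.$$
Both are at most $A_\mm$. We find a gain for each of them at one tuple of exponents. The dilations $x_i\mapsto2^{kd_i}x_i$ reduce the $k$-th summand to the case $k=0$, where we write $g_i=\Delta^i_{m_i}f_i$.

\medskip\noindent\textsf{The term $B'_\tau$.} Let $\nu=|S|$. Expand $v_\mm(t)/t$ into terms
$$U(t)\prod_{i\in S'}g_i(x+t^{d_i}e_i),\qquad U(t)=\pm\frac1t\prod_{i\in S\setminus S'}P_t^iP_t^ig_i,\qquad S'\subseteq S.$$
If $j\notin S'$, use $\|P_t^jP_t^jg_j\|_\nu\lesssim2^{-m}\|g_j\|_\nu$ for $t\in[1,2]$. If $j\in S'$, integrate by parts in $t$. The primitive of the product over $S'$ is estimated in $L^{\nu/|S'|}$ by Theorem \ref{smooth}, while $U$ and $\dot U$ are estimated by H\"older's inequality. In either case, the integral over $[1,\tau]$ has $L^1$ norm $\lesssim2^{-cm}\prod_{i\in S}\|g_i\|_\nu$. As $\nu\ge2$, we have $\sum_l\|\Delta_l^if\|_\nu^\nu\lesssim\|f\|_\nu^\nu$. Summation in $k$ therefore yields
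\begin{equation}\label{B1}
\|B'_\tau\|_1\lesssim2^{-cm}\prod_{i\in S}\|f_i\|_\nu.
\end{equation}

\noindent\textsf{The term $B''$.} Relabel so that $1,2\in S$. The summand $k=0$ is
$$\lesssim L^{-1/4}\,Y\prod_{i\in S\setminus\{1,2\}}\|f_i\|_\infty,\qquad Y:=\Big(\int_1^2|v_{1,m_1}v_{2,m_2}|^{4/3}dt\Big)^{3/4}.$$
We claim that $\|Y\|_1\lesssim\|g_1\|_2\|g_2\|_2$. We have $|v_{i,m_i}|\lesssim|g_i(x+t^{d_i}e_i)|+M_ig_i(x)$, and the products containing a maximal function are handled by Cauchy--Schwarz. For the remaining product, freeze $x_3,\dots,x_n$ and let $Q$ be a unit square. The arc $(-t^{d_1},t^{d_2})$, $1\le t\le2$, has nonvanishing curvature. So Jensen's inequality and (F4) bound the integral over $Q$ by
$$\Big(\int_Q\int_1^2|g_1(x+t^{d_1}e_1)g_2(x+t^{d_2}e_2)|^{4/3}dt\,dx_1dx_2\Big)^{3/4}\lesssim\|g_1\|_{L^2(CQ)}\|g_2\|_{L^2(CQ)}.$$
Summing over $Q$ and integrating in the frozen variables proves the claim. Summation in $k$ then gives
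\begin{equation}\label{B2}
\|B''\|_1\lesssim L^{-1/4}\|f_1\|_2\|f_2\|_2\prod_{i\in S\setminus\{1,2\}}\|f_i\|_\infty.
\end{equation}

Consider the segment from the reciprocal exponents of \eqref{B1}, or of \eqref{B2}, to $(1/p_i)_{i\in S}$. It can be prolonged slightly without leaving the range of ii). Interpolation gives $c',c''>0$ such that
$$\|B_\mm\|_q\lesssim(1+m)^n\big(L2^{-c'm}+L^{-c''}\big).$$
Choosing $L\approx2^{c'm/2}$ proves iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Let $H^\mm_{a,b}=\int_a^bU_Sv_\mm\frac{dt}t$ and $U^*=\prod_{i\notin S}M_if_i$. On each interval $[2^k,2^{k+1}]$, the supremum and the total variation of $U_S$ are $O(U^*)$. Integration by parts on these intervals gives $\sup_{a,b}|H^\mm_{a,b}|\lesssim U^*B_\mm$. Also $V^1H^\mm\lesssim U^*A_\mm$. Consequently
$$V^2H^{S,+}\lesssim U^*\sum_{\mm}(A_\mm B_\mm)^{1/2}.$$
For $r\ge1$, parts ii) and iii) of Lemma \ref{AB} show that the terms of the series decay exponentially in $L^q$. Interpolation with i), with a small weight on i), preserves this decay at all nearby tuples.
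\end{proof}

\subsection{Terms with one oscillating factor}

\begin{theorem}\label{single}
If $|S|=1$ and $\varrho>2$, then $\|V^\varrho(H^{S,+}-H^{S,-})\|_r\lesssim\prod\|f_i\|_{p_i}$ for all exponents \eqref{exp}.
\end{theorem}

\begin{proof}[Proof, assuming Theorem \ref{para}]
Relabel so that $S=\{n\}$, and write $U=U_S$. If $d_n$ is even, the operator vanishes. If $d_n$ is odd, it equals $-\int_a^bU\dot h\,dt$, where
$$h(t):=\frac1{d_n}\int_{|y|>t^{d_n}}f_n(x+ye_n)\,\frac{dy}y.$$
The function $\tilde f_n:=h(0+)$ is a multiple of the Hilbert transform of $f_n$ in the variable $x_n$. Put $R(t):=h(t)-P_t^nP_t^n\tilde f_n$. Then
$$\int_a^bU\dot h\,dt=\Pi_{a,b}(f_1,\dots,f_{n-1},\tilde f_n)+\big[UR\big]_a^b-\int_a^b\dot UR\,dt.$$
The variation of the first term is bounded by Theorem \ref{para}, and that of the second by (F1). The variation of the third is
$$\lesssim\Big(\int_0^\infty|R|^2\frac{dt}t\Big)^{1/2}\sum_{i<n}\Big(\int_0^\infty|t\dot u_i|^2\frac{dt}t\Big)^{1/2}\prod_{l\ne i,n}M_lf_l.$$
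Here $R(t)$ is the convolution of $f_n$ in $x_n$ with $\kappa_{t^{d_n}}$, where $\kappa$ is a multiple of $y^{-1}\one_{|y|>1}-\phi_2*\mathrm{p.v.}\,y^{-1}$. This kernel is odd, has bounded variation, and is $O((1+|y|)^{-3})$. Thus (F2) applies to all the square functions above.
\end{proof}

Relations \eqref{decH} and \eqref{decM}, with Theorems \ref{high} and \ref{single}, give the bound for $V^\varrho H$ on Schwartz functions and the bound for $M_\G$ on nonnegative Schwartz functions. The latter extends to all $f_i\in L^{p_i}$ by Fatou's lemma. Since $|H_{a,b}|\le\frac{2b}aM_\G$, approximation and Fatou's lemma extend the former as well. This reduces Theorem \ref{main} to Theorem \ref{para}.

\section{Boundedness properties of the twisted paraproduct}

From now on the $d_i$ are arbitrary positive reals and, without loss of generality, all functions are real valued.

Fix a measurable set $E\subset\R^n$ with $|E|\le1$, and a number $0<\delta\le1$. We say that $f_i\in L^2\cap L^\infty$ is \emph{normalized} if
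\begin{equation}\label{norm}
\delta\|f_i\|_2^2\le1\qquad\text{and}\qquad G_if_i+\widetilde V^3u_i\le1\ \text{ on }E.
\end{equation}
Given a finite grid $0<a=t_0<\dots<t_K=b$, a \emph{step process} is a family of bounded measurable functions $\theta(t)$, $a\le t<b$, which vanish outside $E$ and do not depend on $t$ within any interval $[t_k,t_{k+1})$. It \emph{has at most $J$ jumps} if, for every $x$, the function $t\mapsto\theta(t)(x)$ has at most $J$ discontinuities. Their location may depend on $x$.

The following estimate involves only two directions. It is proved in Section \ref{sec:two}.

\begin{proposition}\label{key}
Let $i\ne j$ and let $f_i,f_j$ be normalized. Let $\zeta,\theta$ be step processes with at most $J\ge1$ jumps, and put $Z:=\zeta+\theta u_j$. If $|\theta|\le1$ and $|Z|\le\lambda$, then for every $\e>0$,
$$\Big|\int_a^b\langle Z,\dot u_i\rangle\,dt\Big|\lesssim_\e\delta^{-\e}\big(1+\lambda\sqrt J\big).$$
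The constant depends only on $\e$.
\end{proposition}

\subsection{From two directions to $n$ directions}

For $N\ge1$ define the multi-sublinear operator
$$\Pi^{(N)}(\vec f):=\sup_{0<\tau_0\le\dots\le\tau_N}\sum_{\nu=1}^N|\Pi_{\tau_{\nu-1},\tau_\nu}(\vec f)|.$$

\begin{proposition}\label{cond}
If $f_1,\dots,f_n$ are normalized, then $\int_E\Pi^{(N)}(\vec f)\lesssim_\e\delta^{-\e}\sqrt N$ for every $\e>0$.
\end{proposition}

\begin{proof}
By continuity and monotone convergence, we may restrict the $\tau_\nu$ to a finite grid with endpoints $a,b$. Write $u=(u_1,\dots,u_{n-1})$ and $\Phi(u)=u_1\cdots u_{n-1}$. After linearization we must estimate
$$\int_a^b\langle\chi\,\Phi(u),\dot u_n\rangle\,dt,$$
where $\chi$ is a step process with $|\chi|\le1$ and at most $N+1$ jumps.

Let $L$ be a large integer. Since the $f_i$ are bounded, we can refine the grid so that $u$ oscillates by at most $2^{-L}$ on each grid interval, uniformly in $x$. For $0\le l\le L$ and $x\in E$, define a step function $\bar u^l$ as follows. Its initial value is $u(a)$. At a grid point $t_k$, it is reset to $u(t_k)$ if its current value differs from $u(t_k)$ by more than $2^{-l}$. Then $|u-\bar u^l|\le2^{1-l}$. By \eqref{norm}, $|\bar u^l|\lesssim1$ and $\bar u^l$ has $O(2^{3l})$ jumps.

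Consider the Taylor approximations
$$\Phi^l:=\Phi(\bar u^l)+\nabla\Phi(\bar u^l)\cdot(u-\bar u^l),\qquad\Phi^{-1}:=0.$$
For $l\ge1$ we have
\begin{equation}\label{taylor}
\Phi^l-\Phi^{l-1}=c^l+\sum_{j<n}\beta_j^l\,(u_j-\bar u^l_j),
\end{equation}
with the step coefficients
\begin{align*}
c^l&=\Phi(\bar u^l)-\Phi(\bar u^{l-1})-\nabla\Phi(\bar u^{l-1})\cdot(\bar u^l-\bar u^{l-1})=O(2^{-2l}),\\
\beta^l&=\nabla\Phi(\bar u^l)-\nabla\Phi(\bar u^{l-1})=O(2^{-l}).
\end{align*}
For $l=0$, \eqref{taylor} holds with bounded coefficients. Attach $c^l$ to the term $j=1$. Then, for a large constant $C$,
$$\chi\,(\Phi^l-\Phi^{l-1})=C2^{-l}\sum_{j<n}Z_{l,j},$$
where $Z_{l,j}$ satisfies the hypotheses of Proposition \ref{key} with $i=n$, $\lambda=2^{-l}$ and $J\lesssim N+2^{3l}$. Finally, $|\Phi(u)-\Phi^L|\lesssim2^{-2L}$ on $E$. Therefore
$$\Big|\int_a^b\langle\chi\,\Phi(u),\dot u_n\rangle\,dt\Big|\lesssim_\e\delta^{-\e}\sum_{l=0}^L2^{-l}\Big(1+2^{-l}\big(\sqrt N+2^{3l/2}\big)\Big)+2^{-2L}\int_a^b\|\dot u_n\|_\infty\,dt.$$
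The sum is $O(\sqrt N)$, and the last term tends to zero as $L\to\infty$.
\end{proof}

\subsection{The proof of Theorem \ref{para}}

We first prove the restricted weak type estimate
\begin{equation}\label{rwt}
\|\Pi^{(N)}(\vec f)\|_{L^{r,\infty}}\lesssim\sqrt N\prod_{i=1}^n|E_i|^{1/p_i}\qquad\text{whenever }|f_i|\le\one_{E_i},
\end{equation}
for all exponents \eqref{exp}. Here $0<|E_i|<\infty$. Suppose that $\Pi^{(N)}(\vec f)>\alpha$ on a set $E_0$ of finite positive measure. The dilations $x_i\mapsto\tau^{d_i}x_i$ allow us to assume $|E_0|=1$. We then need to bound $\alpha$ by the right side of \eqref{rwt}.

Fix $\e>0$ so small that all the numbers $\frac1{p_i}\pm\e$ lie in $(0,1)$. Put $\Theta_i=\max\{|E_i|,|E_i|^{-1}\}$. Let $\frac1{q_i}=\frac1{p_i}-\e$ if $|E_i|\ge1$, and $\frac1{q_i}=\frac1{p_i}+\e$ otherwise. Thus
$$\Theta_i^\e|E_i|^{1/q_i}=|E_i|^{1/p_i}.$$
Set $\alpha_i=C|E_i|^{1/q_i}$ and
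$$E:=\{x\in E_0:\ G_if_i+\widetilde V^3u_i\le\alpha_i\ \text{ for all }i\}.$$
By (F1), (F2) and Chebyshev's inequality, $|E|\ge\frac12$ if $C\ge1$ is large enough. Moreover, $\|f_i/\alpha_i\|_2^2\le|E_i|^{1-2/q_i}\le\Theta_i$. So the functions $f_i/\alpha_i$ are normalized for $\delta=\prod_i\Theta_i^{-1}$. Proposition \ref{cond} gives
$$\frac\alpha2\le\int_E\Pi^{(N)}(\vec f)\lesssim\sqrt N\prod_i\Theta_i^\e\alpha_i\lesssim\sqrt N\prod_i|E_i|^{1/p_i}.$$
This proves \eqref{rwt}.

The range \eqref{exp} is open, so multilinear Marcinkiewicz interpolation yields
\begin{equation}\label{strong}
\|\Pi^{(N)}(\vec f)\|_r\lesssim\sqrt N\prod_i\|f_i\|_{p_i}.
\end{equation}
This holds first for simple functions, and then for all $f_i\in L^{p_i}$ by Fatou's lemma.

In any partition, the $2^l$-th largest of the numbers $|\Pi_{t_{\nu-1},t_\nu}|$ is at most $2^{-l}\Pi^{(2^{l+1})}$. Hence
$$V^\varrho\Pi\le\sum_{l\ge0}2^{l/\varrho-l}\,\Pi^{(2^{l+1})}.$$
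For $\varrho>2$, \eqref{strong} shows that the terms decay geometrically in $L^r$. This proves Theorem \ref{para}, subject to Proposition \ref{key}.\qed

\section{The two-dimensional estimate}\label{sec:two}

Here we prove Proposition \ref{key}. All constants in this section are absolute, apart from their dependence on $\e$. The parameter $t$ stays in the compact interval $[a,b]$, and $|E|<\infty$. Also, the heat extensions by which we divide are at least $\delta$. This justifies the differentiations and integrations by parts below. Derivatives in $t$ are taken between grid points, and the jumps are accounted for separately.

\subsection{Weighted heat flows}

Put $W:=\one_E+\delta$ and $I:=4\log(2/\delta)\ge1$. In this subsection we fix $k\in\{i,j\}$ and abbreviate $P=P^k_t$, $\p=\p_k$, $s=s_k(t)$ and $w=PW\ge\delta$. For bounded $\varphi$ vanishing outside $E$, define
$$K_k\varphi:=\one_E\,P\Big(\frac{P\varphi}w\Big),\qquad D_k\varphi:=\sqrt{2\dot sw}\ \p\Big(\frac{P\varphi}w\Big).$$
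The operator $K_k$ is symmetric, and $|P\varphi|\le\|\varphi\|_\infty w$. Hence $K_k$ is a contraction on $L^\infty(E)$, on $L^1(E)$ and on $L^2(E)$.

For solutions $A,B,w$ of the heat equation, a direct computation gives
$$(\p_s-\p^2)\frac{AB}w=-2w\,\p\Big(\frac Aw\Big)\,\p\Big(\frac Bw\Big).$$
Since $\langle K_k\varphi,\psi\rangle=\int P\varphi\,P\psi/w$, it follows that
\begin{equation}\label{Kdot}
\langle\dot K_k\varphi,\psi\rangle=-\langle D_k\varphi,D_k\psi\rangle.
\end{equation}

Next, let $\eta(w)=w\log(w/\delta)-w+\delta\ge0$. Then $\p_s\int\eta(w)=-\int|\p w|^2/w$. By Jensen's inequality, $\int\eta(w)\le\int\eta(W)\le2\log(2/\delta)$. Therefore
\begin{equation}\label{fisher}
\int_a^b2\dot s\int\frac{|\p w|^2}w\,dx\,dt\le I.
\end{equation}

\begin{lemma}\label{pair}
If $Y(t)$ vanishes outside $E$ and $|Y|\le\lambda$, then
$$\Big|\int_a^b\langle Y,\dot u_k\rangle\,dt\Big|\le\sqrt2\,\Big[\Big(\int_a^b\|D_kY\|_2^2\,dt\Big)^{1/2}+\lambda\sqrt I\Big].$$
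\end{lemma}

\begin{proof}
Since $u_k=PPf_k$, we have $\langle Y,\dot u_k\rangle=-2\dot s\int\p PY\cdot\p Pf_k$. By \eqref{norm},
$$\int_a^b2\dot s\int w\,|\p Pf_k|^2\,dx\,dt\le\int W(G_kf_k)^2\le|E|+\delta\|f_k\|_2^2\le2.$$
On the other hand,
$$\sqrt{\frac{2\dot s}w}\ \p PY=D_kY+\frac{PY}w\,\sqrt{\frac{2\dot s}w}\ \p w,\qquad\Big|\frac{PY}w\Big|\le\lambda.$$
The lemma follows from Cauchy--Schwarz and \eqref{fisher}.
\end{proof}

\subsection{A sequence of energies and its convexity}

For $m\ge0$, let the subscript $(m)$ stand for $i$ if $m$ is even and for $j$ if $m$ is odd. Define
$$Z^0:=Z,\qquad Z^{m+1}:=\theta\,K_{(m)}Z^m,\qquad\E_m:=\Big(\int_a^b\|D_{(m)}Z^m\|_2^2\,dt\Big)^{1/2}.$$
Each $Z^m$ vanishes outside $E$ and satisfies $|Z^m|\le\lambda$, and each $\E_m$ is finite. Set
$$\Lambda:=1+\lambda\sqrt{JI}.$$
By Lemma \ref{pair}, the integral in Proposition \ref{key} is $O(\E_0+\Lambda)$. Since $I\lesssim_\e\delta^{-\e}$, it suffices to prove that
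\begin{equation}\label{goal}
\E_0\lesssim_\e\delta^{-\e}\Lambda\qquad\text{for every }\e>0.
\end{equation}

\begin{lemma}\label{convex}
For every $m\ge0$,
$$\E_m^2\lesssim(m+1)\Lambda^2+\sum_{l=1}^m\E_{m-l}\E_{m+l}+\E_{2m+1}.$$
\end{lemma}

\begin{proof}
Let $\gamma(t):=\langle K_{(m)}Z^m,Z^m\rangle$, so that $0\le\gamma\le\lambda^2$. This expression contains two copies of $Z$ and $2m$ copies of $\theta$. They are linked by operators that depend continuously on $t$ and contract both $L^1(E)$ and $L^\infty(E)$. At a grid point, change these factors one at a time. The jump of $\gamma$ is then at most
$$2\lambda\|\text{jump of }Z\|_1+2m\lambda^2\|\text{jump of }\theta\|_1.$$
For each $x\in E$, the function $Z$ has at most $2J$ jumps, each of size at most $2\lambda$, and $\theta$ has at most $J$ jumps, each of size at most $2$. So the absolute values of the jumps of $\gamma$ add up to $O((m+1)J\lambda^2)$, and
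\begin{equation}\label{gam}
\Big|\int_a^b\dot\gamma\,dt\Big|\lesssim(m+1)\Lambda^2.
\end{equation}

Between grid points, \eqref{Kdot} gives
$$\dot\gamma=-\|D_{(m)}Z^m\|_2^2+2\langle K_{(m)}Z^m,\dot Z^m\rangle.$$
Let $k\ge1$ and let $k'$ have the same parity as $k$. We have
$$\dot Z^k=\theta\dot K_{(k-1)}Z^{k-1}+\theta K_{(k-1)}\dot Z^{k-1},$$
and $(k-1)=(k'+1)$. Moving $\theta$ to the other side, and using \eqref{Kdot} and the symmetry of $K_{(k-1)}$, we obtain
$$\langle K_{(k')}Z^{k'},\dot Z^k\rangle=-\langle D_{(k'+1)}Z^{k'+1},D_{(k-1)}Z^{k-1}\rangle+\langle K_{(k'+1)}Z^{k'+1},\dot Z^{k-1}\rangle.$$
Apply this $m$ times, starting from $k=k'=m$, and then use $\dot Z^0=\theta\dot u_j$. The result is
$$\dot\gamma=-\|D_{(m)}Z^m\|_2^2-2\sum_{l=1}^m\langle D_{(m+l)}Z^{m+l},D_{(m-l)}Z^{m-l}\rangle+2\langle Z^{2m+1},\dot u_j\rangle.$$
Integrate in $t$. We use \eqref{gam} on the left and Cauchy--Schwarz in the sum. Since $(2m+1)=j$, Lemma \ref{pair} bounds the last term by $O(\E_{2m+1}+\Lambda)$.
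\end{proof}

\subsection{Slow growth of the energies}

So far we have not used that the two heat flows act in different variables. We use it now.

\begin{lemma}\label{growth}
For every $m\ge2$ we have $\E_m\le\E_{m-2}+C\Lambda/\delta$, with $C$ independent of $m$.
\end{lemma}

\begin{proof}
Assume that $m$ is even; for odd $m$ exchange $i$ and $j$. Write $(x,y)=(x_i,x_j)$. The other $n-2$ variables are omitted from the notation, and are integrated in all norms and in the quantities $\mathcal B,\mathcal Q$ below. Put $s=s_i(t)$, $\sigma=s_j(t)$ and $w=P_t^jW$. Define
$$F_{y,y_1,y_2}(x):=\frac{\theta(x,y_1)\,\theta(x,y_2)}{w(x,y)},\qquad d\pi:=\phi_\sigma(y-y_1)\phi_\sigma(y-y_2)\,dy\,dy_1\,dy_2,$$
and
$$\mathcal B:=\int\|\phi_{s/2}*F_{y,y_1,y_2}\|_2^2\,d\pi,\qquad\mathcal Q:=\int\|\phi_{s/2}'*F_{y,y_1,y_2}\|_2^2\,d\pi.$$

\noindent\textsf{Step 1.} We claim that
\begin{equation}\label{Qest}
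\int_a^b\dot s\,\mathcal Q\,dt\lesssim\frac{JI}\delta.
\end{equation}

For fixed $\theta$, regard $\mathcal B$ as a function of $(s,\sigma)$. The heat equation gives $\p_s\mathcal B=-\mathcal Q$. To differentiate in $\sigma$, expand the square:
$$\mathcal B=\iiint\phi_s(x-\tilde x)\,\frac{z^2}{w\tilde w}\,dy\,dx\,d\tilde x.$$
Here $w=w(x,y)$, $\tilde w=w(\tilde x,y)$, and
$$z=\int\phi_\sigma(y-y_1)\,\theta(x,y_1)\theta(\tilde x,y_1)\,dy_1.$$
These three functions solve the heat equation in $(\sigma,y)$, and $|z|\le\min\{w,\tilde w\}$. With $\alpha=\p_yw/w$ and $\tilde\alpha=\p_y\tilde w/\tilde w$, the chain rule gives
$$(\p_\sigma-\p_y^2)\frac{z^2}{w\tilde w}=-\frac{2\big(\p_yz-z(\alpha+\tilde\alpha)\big)^2}{w\tilde w}+\frac{2z^2\alpha\tilde\alpha}{w\tilde w}\le\alpha^2+\tilde\alpha^2.$$
Hence $\p_\sigma\mathcal B\le\frac2\delta\int|\p_yw|^2/w$. By \eqref{fisher}, $\int_a^b\dot\sigma\,\p_\sigma\mathcal B\,dt\le I/\delta$.

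Since $z^2/(w\tilde w)\le|z|/\delta$, we have $0\le\mathcal B\le1/\delta$. If $z$ jumps to $z_*$ at a grid point, then $|z^2-z_*^2|/(w\tilde w)\le2|z-z_*|/\delta$. So the jump of $\mathcal B$ is at most $\frac4\delta\|\text{jump of }\theta\|_1$, and the jumps add up to at most $8J/\delta$. Integrating the identity $\dot s\,\mathcal Q=-\dot{\mathcal B}+\dot\sigma\,\p_\sigma\mathcal B$ proves \eqref{Qest}.

\medskip\noindent\textsf{Step 2.} For fixed $t$, consider the operator
$$\mathcal Lc:=P_t^i\big(\theta K_j(\theta P_t^ic)\big).$$
We claim that, if $c$ and $\p_ic$ are bounded,
\begin{equation}\label{comm}
\|\p_i\mathcal Lc-\mathcal L\p_ic\|_2^2\le\|c\|_\infty^2\,\mathcal Q.
\end{equation}
The identity $\phi_s(x_1-x)\phi_s(x-x_2)=\phi_{2s}(x_1-x_2)\,\phi_{s/2}(\frac{x_1+x_2}2-x)$ shows that
$$\mathcal Lc(x_1,y_1)=\iiint(\phi_{s/2}*F_{y,y_1,y_2})\big(\tfrac{x_1+x_2}2\big)\,c(x_2,y_2)\ \phi_{2s}(x_1-x_2)\phi_\sigma(y_1-y)\phi_\sigma(y-y_2)\,dx_2\,dy\,dy_2.$$
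The kernel of $\p_i\mathcal L-\mathcal L\p_i$ is obtained by applying $\p_{x_1}+\p_{x_2}$ to the kernel of $\mathcal L$. So this commutator is given by the same formula with $\phi_{s/2}'$ in place of $\phi_{s/2}$. The last three factors form a probability density in $(x_2,y,y_2)$. Jensen's inequality, followed by integration in $(x_1,y_1)$, gives \eqref{comm}.

\medskip\noindent\textsf{Step 3.} Put $\rho=P_t^iW$, and $c^k=P_t^iZ^k/\rho$ for even $k$. Then
$$|c^k|\le\lambda,\qquad c^m=\frac{\mathcal Lc^{m-2}}\rho,\qquad\E_k=\|\p_ic^k\|_{L^2(2\dot s\rho\,dx\,dy\,dt)}.$$
The operator $\rho^{-1}\mathcal L$ is a contraction on $L^2(\rho)$, because it is the composition of three contractions:
\begin{itemize}
\item $c\mapsto\one_EP^i_tc$, from $L^2(\rho)$ to $L^2(E)$, since $\int_E|P_t^ic|^2\le\int WP_t^i(c^2)=\int\rho c^2$;
\item $\theta K_j\theta$, on $L^2(E)$;
\item $\varphi\mapsto P_t^i\varphi/\rho$, which is the adjoint of the first map.
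\end{itemize}
Now write
$$\p_ic^m=\frac{\mathcal L\p_ic^{m-2}}\rho+\frac{(\p_i\mathcal L-\mathcal L\p_i)c^{m-2}}\rho-c^m\,\frac{\p_i\rho}\rho,$$
and take norms in $L^2(2\dot s\rho\,dx\,dy\,dt)$. The first term contributes at most $\E_{m-2}$. By \eqref{comm}, \eqref{Qest} and $\rho\ge\delta$, the second contributes $O(\lambda\sqrt{JI}/\delta)$. By \eqref{fisher}, the third contributes at most $\lambda\sqrt I$.
\end{proof}

\subsection{The proof of \eqref{goal}}

Define $\mu_0:=1$ and $\mu_{m+1}:=1+\E_m/\Lambda$ for $m\ge0$. Lemmas \ref{convex} and \ref{growth} imply that, for an absolute constant $C_0\ge2$ and all $m\ge1$,
\begin{equation}\label{seq}
\mu_m^2\le C_0m\max_{1\le l\le m}\mu_{m-l}\mu_{m+l},\qquad\mu_m\le mX,
\end{equation}
where $X:=\max\{\mu_1,\mu_2\}+C_0/\delta$ is finite.

Let $0<\e\le\frac14$, and put $C_\e:=2+4\e^{-3}\log(C_0\e^{-2})$ and $A:=\e\log X+C_\e$. We claim that
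\begin{equation}\label{maxp}
\log\mu_m\le A\sqrt m\qquad\text{for all }m\ge0.
\end{equation}
The sequence $\log\mu_m-A\sqrt m$ vanishes at $m=0$ and tends to $-\infty$. If \eqref{maxp} fails, it has a positive maximum at some $m\ge1$. At that point, the second inequality in \eqref{seq} gives $A\sqrt m\le\log X+\sqrt m$. Since $A-1>\e\log X$, this forces $m\le\e^{-2}$. The first inequality in \eqref{seq} and the maximality of $m$ give, for some $1\le l\le m$,
$$A\big(2\sqrt m-\sqrt{m-l}-\sqrt{m+l}\big)\le\log(C_0m).$$
The expression in parentheses is at least $\frac14m^{-3/2}$. Thus $A\le4\e^{-3}\log(C_0\e^{-2})<C_\e$, a contradiction. This proves \eqref{maxp}.

Taking $m=1,2$ in \eqref{maxp}, we find
$$X\le e^{2C_\e}X^{2\e}+C_0/\delta.$$
As $X$ is finite and $2\e\le\frac12$, it follows that $X\lesssim_\e1/\delta$. One more application of \eqref{maxp} gives $\mu_1\le e^{C_\e}X^\e\lesssim_\e\delta^{-\e}$, which is \eqref{goal}. This completes the proof of Proposition \ref{key}, and with it the proofs of Theorems \ref{para} and \ref{main}.\qed

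\section{Commuting flows and maximal modulations}

\begin{proof}[Proof of Corollary \ref{cor}]
i) We use Calder\'on's transference argument. Write $T^x=T_1^{x_1}\cdots T_n^{x_n}$ and $Q=\prod_i[-R^{d_i},R^{d_i}]$. Let $V_R(\omega)$ be the variation in question, restricted to partitions contained in $(0,R]$. Put $F_i^\omega(x)=f_i(T^x\omega)\one_{2Q}(x)$. Then $V_R(T^x\omega)\le V^\varrho H(\vec F^\omega)(x)$ for $x\in Q$. Theorem \ref{main} and H\"older's inequality give
$$|Q|\,\|V_R\|_r^r\lesssim\int_\Omega\prod_i\|F_i^\omega\|_{p_i}^r\,d\omega\le|2Q|\prod_i\|f_i\|_{p_i}^r.$$
Now let $R\to\infty$.

ii) Restrict to $b\le R$, with $R\ge1$, and linearize the supremum in $\lambda$ by a measurable function $\lambda(x)$. Let $\mathcal C(x)$ be the remaining supremum over $a<b\le R$. Take $h\ge0$ with $\|h\|_{r'}=1$, and put $Q=\prod_{j=1}^k[-R^{m_j},R^{m_j}]$.

Apply i) to the $n+k$ degrees $d_1,\dots,d_n,m_1,\dots,m_k$ on $\Omega=\R_x\times\R^k_y$. The first $n$ flows translate $x$, and the others translate $y_1,\dots,y_k$. As inputs take
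$$f_i(x)\one_{2Q}(y)\in L^{p_i},\qquad h(x)^{1/k}e^{\mathrm i\lambda_j(x)y_j}\one_{2Q}(y)\in L^{kr'}.$$
The target space is $L^1$, and for $y\in Q$ the variation is at least $h(x)\mathcal C(x)$. Hence
$$|Q|\int h\,\mathcal C\,dx\lesssim|2Q|\prod_i\|f_i\|_{p_i}.$$
Take the supremum over $h$ and let $R\to\infty$.
\end{proof}

\end{document}
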